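\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Characterization of pluricanonical birationality by volumes of covering families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\KK}{{\mathcal K}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nklt}{Nklt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be an $n$-fold of general type. If $X$ is covered by $d$-folds
of volume less than $m^{-d}$, then its $m$-canonical map is not
birational. We prove a converse in every dimension, in which the
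exponent is off only by the factor $1+\frac12+\cdots+\frac1n$. It
follows that the canonical stability index $r_n$ and the minimal
volume $v_n$ satisfy
$v_n^{-1/n}\le r_n\le v_n^{-(2+o(1))(\log n)/n}$, and that
$r_n=v_n^{-(1+O(1/n))/n}$ for infinitely many $n$. The proof uses a
new criterion, obtained by reduction modulo $p$, which deduces
birationality from a single isolated non-klt point.
\end{abstract}
\maketitle

\section{\bf Introduction}

Varieties are complex unless stated otherwise. For a smooth projective
variety $X$ of general type, let $\varphi_m$ be the $m$-canonical map
and let $r(X)$ be the least positive integer such that $\varphi_m$ is
birational for all $m\ge r(X)$.

Since the work of Bombieri \cite{Bom} on surfaces, one expects that a
pluricanonical map fails to be birational only when the variety is
swept out by small subvarieties. Our starting point is the following
instance of this principle.

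\begin{thm}[Chen--Zhang \cite{CZ}]
For a minimal threefold of general type with $p_g\ge5$, the map
$\varphi_4$ is non-birational exactly when the threefold is
birationally fibred by curves of genus $2$ and canonical degree $1$.
\end{thm}

We look for a form of the principle that holds for all $m$, in all
dimensions, and with no assumption on the invariants. This is closely
tied to the two basic constants of the subject,
$$r_n=\max r(X),\qquad v_n=\min\vol(X),$$
where $X$ runs over all $n$-folds of general type. Both exist by
Hacon--M$^{\rm c}$Kernan \cite{HM}, Takayama \cite{Ta} and Tsuji
\cite{Ts}. Small volume is an obvious obstruction to birationality, and
it gives $r_n\ge v_n^{-1/n}$. The question is how much of $r_n$ this
obstruction explains.

\begin{setup}{\bf Known works.}
The theorem of Chen and Zhang was developed further for threefolds in
\cite{CH,JL}. One has $27\le r_3\le57$ (see \cite{Ch}), and Bie, Du
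and Yu \cite{BDY} recently proved that $v_3=1/420$. Chen and Liu
\cite{CL} showed that $r(X)\le r_{n-1}$ when $\vol(X)$ is large. For
Gorenstein minimal models Han \cite{Han} bounds $r(X)$ linearly in $n$.
The general case is very different, since Esser, Totaro and Wang
\cite{ETW} proved that
\begin{equation}\label{etw}
v_n<2^{-2^{n/2}}\quad\text{for }n\gg0.
\end{equation}
The induction of \cite{HM,Ta,Ts} bounds $r_n$ by an expression of the
shape
\begin{equation}\label{old}
\prod_{d=1}^n\bigl(1+2d\,v_d^{-1/d}\bigr),
\end{equation}
in which every dimension contributes its obstruction in full. In terms
of $v_n$ alone this gives $r_n\le v_n^{-O(1)}$.
\end{setup}

Put $H_n=1+\frac12+\cdots+\frac1n$. For $1\le k\le n=\dim X$, let
$\delta_k=\delta_k(X)$ be the supremum of $1$ and of all numbers
$w^{-1/d}$ such that $1\le d\le k$ and $X$ is covered by $d$-folds of
volume $w$ (Definition \ref{cover}). Here the volume is the canonical
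volume of a smooth model, and $X$ counts as covering itself. The main
theorem reads as follows.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety of general type of dimension
$n\ge2$. Then
$$\delta_n\ \le\ r(X)\ \le\
(n+1)^{3H_n+1}\;\delta_n\prod_{k=1}^{n-1}\delta_k^{\,1/(k+1)}.$$
Moreover:
\begin{itemize}
\item[(i)] If $X$ is covered by $d$-folds of volume $w$ and
$w^{1/d}<1/m$, then $\varphi_m$ is not birational.
\item[(ii)] If $m\ge(n+1)^{3H_n+1}$ and $\varphi_m$ is not birational,
then $X$ is covered by $d$-folds of volume $w$, for some $d\ge1$, with
$$w^{1/d}<(n+1)^3\Bigl(\frac{n+1}{m}\Bigr)^{1/H_n}.$$
\end{itemize}
\end{thm}

Thus the obstruction from dimension $k<n$ enters only through its
$(k+1)$-st root. The remaining factor is $e^{O(\log^2n)}$, where
\eqref{old} has $e^{O(n\log n)}$.

Our induction has to choose a new general point at each step, so it
cannot keep track of two prescribed points. The next result shows that
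one point is enough.

\begin{thm}\label{one}
Let $L$ be a big divisor on a smooth projective variety $X$, and let
$x\in X$ be very general. Suppose that $x$ is an isolated point of the
non-klt locus of $(X,D)$ for some effective $D\sim_\bQ tL$. Then
$|K_X+M|$ gives a birational map for every divisor $M$ such that
$M-2tL$ is big.
\end{thm}

As an application, the constants $r_n$ and $v_n$ nearly determine each
other.

\begin{thm}\label{app}
The following statements hold, with absolute implied constants.
\begin{itemize}
\item[(i)] $v_n^{-1/n}\le r_n\le v_n^{-(2+o(1))(\log n)/n}$ as
$n\to\infty$.
\item[(ii)] For infinitely many $n$ one has
$$r_n=v_n^{-(1+O(1/n))/n}.$$
In the same dimensions, every $n$-fold of general type with
$r(X)\ge r_n^{4/5}$ satisfies $r(X)=\vol(X)^{-(1+O(1/n))/n}$.
\end{itemize}
\end{thm}

In the dimensions of (ii) the trivial lower bound for $r_n$ therefore
has the correct exponent, and the varieties of largest index have
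nearly minimal volume. We do not prove (ii) for all $n$. Nor do we
obtain anything new on $r_3$, for which our constants are far too
large.

\section{\bf Notation and the set up}

We refer to \cite{Ko} for singularities of pairs, and write $\Nklt$
for the non-klt locus. A {\it very general} point is one outside a
suitable countable union of proper closed subsets.

\begin{defn}\label{cover}
A projective variety $V$ is {\it covered by $d$-folds of volume $w$}
if there are a smooth projective morphism $U\to S$ of smooth
varieties, with connected fibres of dimension $d$ and volume $w$, and
a dominant rational map $U\dashrightarrow V$ which maps a general
fibre birationally onto its image. We call $U\to S$ a {\it covering
family}.
\end{defn}

After cutting $S$ by general hyperplanes we may always assume that
$U\dashrightarrow V$ is generically finite.

\begin{setup}\label{vg}{\bf Very general points.}
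The subvarieties of $V$ are parametrized by countably many smooth
irreducible strata of the Hilbert scheme, over each of which the
universal family has a simultaneous resolution. Remove from $V$ the
closures of the images of the non-dominant families. Every subvariety
through a remaining point is then the birational image of a fibre of a
covering family for which $U\to V$ is a morphism. Degrees are constant
in such a family, and so are volumes, by the invariance of plurigenera
\cite{Siu}.

We also require a very general point to be smooth and to lie on no
proper subvariety defined over $k_0$. Here $k_0$ is a fixed countable
algebraically closed field over which $V$ and the given divisor $L$
are defined.
\end{setup}

\begin{setup}{\bf Maximal multiplicity.}
Let $L$ be an ample $\bQ$-Cartier divisor on a projective variety $V$
of dimension $N$. For a smooth point $y\in V$ put
$$T(V,y)=\sup\{\tfrac1k\mult_y\sigma\ |\ 0\ne\sigma\in H^0(V,kL),\
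kL\text{ Cartier}\}.$$
This number is finite, and counting conditions gives
\begin{equation}\label{count}
T(V,y)^N\ge L^N\cdot V.
\end{equation}
\end{setup}

\begin{setup}\label{sub}{\bf The canonical model.}
Let $Z$ be the canonical model of $X$ (see \cite{BCHM}). It has
canonical singularities and $K_Z$ is ample. We call a subvariety
$V\subset Z$ a {\it centre of cost $t$} if there is an effective
$\Delta\sim_\bQ tK_Z$ such that $V$ is a component of
$\Nklt(Z,\Delta)$ and $(Z,\Delta)$ is log canonical at the generic
point of $V$. We regard $Z$ as a centre of cost $0$.

For such $V\ne Z$, with normalization $V^\nu$, the subadjunction
theorem (\cite{Ka}, \cite[Theorem 1.1]{FH}) says that
$(K_Z+\Delta)|_{V^\nu}\sim_\bQ K_{V^\nu}+B+P$, where $B$ is effective
and $P$ is the push-forward of a nef divisor from a birational model.
So $(1+t+\varepsilon)K_Z|_{V^\nu}-K_{V^\nu}$ is $\bQ$-linearly
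equivalent to an effective divisor for every rational $\varepsilon>0$.
With $d=\dim V$, this yields
\begin{equation}\label{adj}
\vol(V)\le(1+t)^d\,K_Z^d\cdot V.
\end{equation}
\end{setup}

\begin{setup}\label{hy}{\bf Reduction modulo $p$.}
In characteristic $p$, the letter $q$ denotes a power of $p$, and
$\fm^{[q]}$ is the ideal generated by the $q$-th powers of the
elements of $\fm$.

Let $\fa$ be a non-zero ideal on a smooth variety in characteristic
zero, let $\fm$ be the maximal ideal at the generic point of a
subvariety, and let $\rho$ be a positive integer. Spread these data
out over a finitely generated $\mathbb Z$-algebra. By Hara and Yoshida
\cite[Theorem 6.8]{HY}, the multiplier ideal of $\fa^{1/\rho}$ reduces
to the test ideal on a general closed fibre. By the description of
test ideals in \cite[\S2]{BMS}, the following holds on such a fibre.
\begin{itemize}
\item[(a)] If $\fa^{1/\rho}$ is klt at $\fm$ in characteristic zero,
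then $\fa^{\lceil q/\rho\rceil}\not\subset\fm^{[q]}$ for $q\gg0$.
\item[(b)] Otherwise $\fa^{\lceil q/\rho\rceil}\subset\fm^{[q]}$ for
all $q$.
\end{itemize}
\end{setup}

\section{\bf The key technical results}

The first lemma says that a covering family of small degree forces
divisors of large multiplicity. Counting conditions along a moving
subvariety is a familiar device. Related comparisons between degrees
and multiplicities at general points appear in \cite{EKL} and in the
theory of successive minima \cite{AI,Ba}.

\begin{lem}\label{reverse}
Let $L$ be ample on a projective variety $V$ of dimension $N$. Let
$W\subset V$ be a subvariety of dimension $d$, $0<d<N$, passing
through a very general point of $V$. Then for every smooth point
$y\in V$,
$$L^N\cdot V\le\binom Nd\,T(V,y)^{N-d}\,(L^d\cdot W).$$
\end{lem}

\begin{proof}
Put $c=N-d$. By \ref{vg} there is a covering family $U\to S$, with
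$g:U\to V$ generically finite, whose fibres $F$ satisfy
$(g^*L)^d\cdot F=L^d\cdot W$. Take $s>0$ with
$L^N\cdot V>\binom Nd s^c(L^d\cdot W)$. It suffices to show that
$T(V,y)\ge s$.

The normal bundle of $F$ in $U$ is trivial of rank $c$. Hence, for
general $F$, vanishing to order $\lceil ks\rceil$ along $F$ imposes at
most
$$\binom{\lceil ks\rceil+c-1}{c}h^0(F,kg^*L)
=\frac{s^c(L^d\cdot W)}{c!\,d!}\,k^N+o(k^N)$$
conditions on $g^*H^0(V,kL)$. Fix a large divisible $k$ for which this
is less than $h^0(V,kL)$. Since $g$ is generically \'etale, there is a
dense set of points of $V$ at which some non-zero section of $kL$ has
multiplicity at least $ks$. This is a closed condition on the smooth
locus of $V$, so it holds at $y$.
\end{proof}

The second lemma is the cutting step of Angehrn and Siu \cite{AS} (see
also \cite[\S6]{Ko}), taken at a general point of the centre.
Multiplicities are measured with $L=K_Z$.

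\begin{lem}\label{cut}
Let $V\subset Z$ be a centre of cost $t$ and dimension $d>0$ which
meets the smooth locus of $Z$. For general $y\in V$ there is a centre
$V'$, with $y\in V'\subsetneq V$, of cost at most $t+(d+1)/T(V,y)$.
\end{lem}

\begin{proof}
Choose a rational number $s$ with $d<sT(V,y)\le d+1$. For large
divisible $k>s$ there is a non-zero $\sigma\in H^0(V,kL)$ with
$\mult_y\sigma>kd/s$. If $V=Z$, multiply
$\frac sk\operatorname{div}\sigma$ by its log canonical threshold at
$y$ and take a component of the non-klt locus through $y$.

Let $V\ne Z$ and let $\Delta$ be as in \ref{sub}. We may assume that
$\sigma$ lifts to $Z$ and that $\mathcal I_V(kL)$ is globally
generated. Let $G$ be the divisor of a general lift. On a log
resolution of $(Z,\Delta)$ take a divisor $E$ of discrepancy $-1$ with
image $V$. As $y$ is general, $E\to V$ is smooth at some point over
$y$ which lies on no other component of the exceptional locus or of
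the strict transform of $\Delta$. Near this point the fibre $E_y$ has
codimension $d$ in $E$, and the pull-back of $\frac skG$ to $E$ has
multiplicity greater than $d$ along $E_y$. By adjunction
$(Z,\Delta+\frac skG)$ is not log canonical at $y$. The same holds for
$\Theta=(1-\varepsilon)\Delta+\frac skG$ if $\varepsilon>0$ is small
and rational.

Near $y$ we have $\Nklt(Z,\Delta)=V$. By the Koll\'ar--Bertini theorem,
$(Z,\Theta)$ is klt off $V$ in a neighbourhood of $y$. It is also klt
at the generic point of $V$. Let $\Delta'$ be $\Theta$ times its log
canonical threshold at $y$, and let $V'$ be a component of
$\Nklt(Z,\Delta')$ through $y$.
\end{proof}

The last two lemmas concern a smooth projective variety $Y$ of
dimension $n$ over an algebraically closed field $\kappa$ of
characteristic $p$, with function field $\KK$. The first of them plays
the part that differentiation in the parameter plays in \cite{EKL}.

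Let $k\supset\KK$ be a field extension. It defines a $k$-point of
$Y_k$, whose local ring $(R,\fm)$ is the localization of
$k\otimes_\kappa\KK$ at the ideal generated by the elements
$1\otimes a-a\otimes1$, $a\in\KK$. Therefore
$$R/\fm^{[q]}=k\otimes_{\KK^q}\KK.$$

\begin{lem}\label{socle}
The socle of $k\otimes_{\KK^q}\KK$ is one-dimensional over $k$. If
$W\subset\KK$ is a $\KK^q$-subspace such that $k\otimes_{\KK^q}W$
contains the socle, then $W=\KK$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_n$ be a separating transcendence basis of
$\KK/\kappa$. The monomials $z^\gamma$ with
$\gamma\in\{0,\dots,q-1\}^n$ form a basis of $\KK$ over $\KK^q$. With
$u_i=1\otimes z_i-z_i\otimes1$, the algebra is
$k[u_1,\dots,u_n]/(u_1^q,\dots,u_n^q)$. Since
$(b-a)^{q-1}=(b^q-a^q)/(b-a)$, its socle is spanned by
$$\prod_{i=1}^nu_i^{q-1}
=\sum_\gamma z^{(q-1,\dots,q-1)-\gamma}\otimes z^\gamma.$$
The left-hand factors in this sum are linearly independent over
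$\KK^q$. So if the sum vanishes in $k\otimes_{\KK^q}(\KK/W)$, then
every $z^\gamma$ lies in $W$.
\end{proof}

The next lemma is a variant, without ampleness, of an argument of
Musta\c{t}\u{a} and Schwede \cite[Theorem 3.1]{MS}.

\begin{lem}\label{trace}
Let $N$, $H$, $M$ be divisors on $Y$, with $H$ very ample. Assume that
$H^0(Y,N)\subset\KK$ spans $\KK$ over $\KK^q$, and that
$|K_Y+qM-2N-H|\ne\emptyset$. Then there is a dense open set
$Y_0\subset Y$ such that, for any two distinct closed points
$x,y\in Y_0$, some section of $K_Y+M$ vanishes at $y$ and not at $x$.
\end{lem}

\begin{proof}
The first assumption means that the push-forward of $\OO_Y(N)$ under
the $q$-power Frobenius is generically generated by global sections.
So the map
\begin{equation}\label{jets}
H^0(Y,N)\longrightarrow\OO_Y(N)\otimes\OO_Y/\fm_y^{[q]}
\end{equation}
is onto for all $y$ in a dense open set $Y_0$. Shrink $Y_0$ so that
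some section $w$ of $K_Y+qM-2N-H$ has no zero on it.

Choose $g,h\in H^0(Y,H)$ with $g(x)=0$, $g(y)\ne0$ and $h(x)\ne0$, and
choose $s\in H^0(Y,N)$ with $s(x)\ne0$. By \eqref{jets} there is
$s'\in H^0(Y,N)$ such that $u=hs-gs'$ lies in $\fm_y^{[q]}$. Clearly
$u(x)\ne0$. Let $z_1,\dots,z_n$ be local coordinates at $x$, and
trivialize $M$ there. By \eqref{jets} at $x$, there is
$s''\in H^0(Y,N)$ with
$$uws''\equiv(z_1\cdots z_n)^{q-1}\,dz_1\wedge\dots\wedge dz_n
\pmod{\fm_x^{[q]}}.$$
Now apply the trace of Frobenius
$H^0(Y,K_Y+qM)\to H^0(Y,K_Y+M)$. Locally it maps $\fm^{[q]}\omega_Y$
into $\fm\,\omega_Y$, and it sends the displayed form to
$dz_1\wedge\dots\wedge dz_n$. The image of $uws''$ is the required
section.
\end{proof}

\section{\bf Proof of the main theorem, Part I}

This section produces an isolated non-klt point at small cost. Put
$L=K_Z$ and $a=\binom{n+2}2$.

\begin{thm}\label{partI}
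There is a very general point of $Z$ which is a centre of cost $t$,
where
$$1+t\le a^2(na)^{H_n-1}\;\delta_n\prod_{k=1}^{n-1}\delta_k^{\,1/(k+1)}.$$
\end{thm}

The idea is to cut with divisors of nearly maximal multiplicity. If
this multiplicity is large, the cut is cheap, and subadjunction bounds
the degree of the next centre from below. If it is small, Lemma
\ref{reverse} gives such a bound instead. The exponent $1/(k+1)$ comes
from combining the two.

\begin{setup}{\bf The chain of centres.}
We construct centres
$$Z=V_0\supsetneq V_1\supsetneq\dots\supsetneq V_l$$
of dimensions $d_j$ and costs $t_j$, with $t_0=0$ and $d_l=0$. Given
$V_j$ with $d_j>0$, choose $y_j\in V_j$ which is very general in each
of $V_0,\dots,V_j$, and general in the sense of Lemma \ref{cut}. This
is possible for $j>0$ because $V_j$ contains $y_{j-1}$, and so lies in
none of the countably many closed sets excluded before. Let
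$V_{j+1}\ni y_j$ be the centre given by Lemma \ref{cut}. The last
centre is the point $y_{l-1}$, which is very general in $Z$.

For $j<l$ put
$$T_j=T(V_j,y_j),\qquad b_j=(L^{d_j}\cdot V_j)^{1/d_j},$$
and for $j\le l$ put $S_j=\min\{1,T_0,\dots,T_{j-1}\}$. Since
$1+\sum_{d=1}^n(d+1)=a$, Lemma \ref{cut} gives
\begin{equation}\label{cost}
1+t_j\le a/S_j.
\end{equation}
\end{setup}

\begin{setup}{\bf Three inequalities.}
Let $j<l$. By \eqref{count},
\begin{equation}\label{A}
b_j\le T_j.
\end{equation}
The variety $V_j$ passes through a very general point of $Z$, so
$\vol(V_j)^{1/d_j}\ge1/\delta_{d_j}$ by \ref{vg}. Together with
\eqref{adj} and \eqref{cost}, this gives
\begin{equation}\label{B}
S_j\le a\,\delta_{d_j}b_j.
\end{equation}
For every $i<j$ the variety $V_j$ also passes through a very general
point of $V_i$. As $\binom{d_i}{d_j}\le n^{d_i-d_j}$, Lemma
\ref{reverse} gives
\begin{equation}\label{C}
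b_i^{d_i}\le(nT_i)^{d_i-d_j}\,b_j^{d_j}.
\end{equation}
\end{setup}

Call an index $j<l$ {\it critical} if $T_j<S_j$.

\begin{claim}\label{step}
If $i<j$ are consecutive critical indices, then
$$b_i\le b_j\prod_{k=d_j}^{d_i-1}(na\,\delta_k)^{1/(k+1)}.$$
\end{claim}

\begin{proof}
We have $S_j=T_i$, so $T_i\le a\delta_{d_j}b_j$ by \eqref{B}.
Substituting this in \eqref{C} and taking $d_i$-th roots, we get
$$b_i\le(na\,\delta_{d_j})^{(d_i-d_j)/d_i}\,b_j.$$
It remains to note that $1/d_i\le1/(k+1)$ and
$1\le\delta_{d_j}\le\delta_k$ for $d_j\le k<d_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partI}]
If no index is critical, then $S_l=1$ and $1+t_l\le a$. Otherwise let
$i$ be the first critical index and $j$ the last. Then $S_i=1$, so
$1/b_i\le a\delta_n$ by \eqref{B}. Also $S_l=T_j\ge b_j$ by \eqref{A}.
The ranges of $k$ in Claim \ref{step} are disjoint for different pairs
of consecutive critical indices. Hence
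$$1+t_l\le\frac a{b_j}
\le a^2\delta_n\prod_{k=1}^{n-1}(na\,\delta_k)^{1/(k+1)},$$
which is the stated bound.
\end{proof}

\section{\bf Proof of the main theorem, Part II}

We first prove Theorem \ref{one}. Assume its hypotheses, and suppose
that $|K_X+M|$ does not give a birational map.

\begin{setup}\label{prep}{\bf Preparation in characteristic zero.}
There is an irreducible closed subset $C\subset X\times X$, different
from the diagonal and dominating both factors, on which
\begin{equation}\label{minor}
s\boxtimes s'-s'\boxtimes s=0\quad\text{for all }s,s'\in H^0(X,K_X+M).
\end{equation}
Indeed, take $C=X\times X$ if $h^0(K_X+M)\le1$. Otherwise take the
closure of a suitable component of the fibre product of $X$ with
itself over the generic point of the image.

Fix a very ample divisor $H$ and a rational $\varepsilon>0$ such that
$M-2tL-2\varepsilon H$ is big. Let $c\le1$ be the log canonical
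threshold of $D$ at $x$. As $x$ is isolated in $\Nklt(X,D)$, some
divisor of discrepancy $-1$ for $(X,cD)$ has centre exactly $x$. So
for rational $c'$ slightly smaller than $c$, the pair $(X,c'D)$ is klt
at $x$, but ceases to be so when $\fm_x^\varepsilon$ is added. Write
$c'D=\frac1\rho\operatorname{div}f$ with $f\in H^0(X,\ell L)$, taking
$\rho$ so divisible that $\beta=\rho\varepsilon$ is an integer. Then
$\ell\le\rho t$, and so
$$B=\rho M-2\ell L-2\beta H$$
is big.

The point $x$ and the section $f$ are defined over a finitely
generated extension of $k_0$, and $x$ lies over the generic point of
$X_{k_0}$. Spreading out, we obtain a smooth affine variety $S$, a
dominant morphism $S\to X$ with graph $\Gamma\subset S\times X$, and a
section $f\in\OO(S)\otimes H^0(X,\ell L)$ with the following property.
If $\fm$ is the maximal ideal at the generic point of $\Gamma$, then
\begin{equation}\label{thr}
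(f)^{1/\rho}\text{ is klt at }\fm,\qquad
(f\fm^\beta)^{1/\rho}\text{ is not klt at }\fm.
\end{equation}
\end{setup}

\begin{setup}{\bf Reduction.}
Take a model of all these data over a finitely generated
$\mathbb Z$-algebra, and pass to the geometric fibre over a general
closed point. Call the resulting field $\kappa$, write $Y$ for the
reduction of $X$, and keep the other symbols. We may assume that:
\begin{itemize}
\item $Y$ is smooth, $H$ is very ample and $B$ is big;
\item $S$ and $C$ are irreducible, $S\to Y$ is dominant, and $C$
dominates both factors and is not the diagonal;
\item $H^0(Y,K_Y+M)$ is spanned by reductions of sections, so that
\eqref{minor} still holds on $C$;
\item the conclusions of \ref{hy} hold for the two ideals in
\eqref{thr}.
\end{itemize}
Put $\KK=\kappa(Y)$ and $k=\kappa(S)\supset\KK$. The local ring of
$S\times Y$ at the generic point of $\Gamma$ is then the ring $R$
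introduced before Lemma \ref{socle}. For a large power $q$ of the
characteristic, put
$$e=\lceil q/\rho\rceil,\qquad N=e(\ell L+\beta H).$$
\end{setup}

\begin{claim}\label{span}
$H^0(Y,N)$ spans $\KK$ over $\KK^q$.
\end{claim}

\begin{proof}
We regard sections of divisors as rational functions. By \ref{hy} and
\eqref{thr}, the class of $f^e$ in $R/\fm^{[q]}$ is non-zero and is
killed by $\fm^{\beta e}$. Every non-zero ideal of $R/\fm^{[q]}$
contains the one-dimensional socle. So $gf^e$ spans the socle for some
$g\in R$, and only the class of $g$ modulo $\fm^{\beta e}$ matters. As
$H$ is very ample, we may take $g\in k\otimes_\kappa H^0(Y,\beta eH)$.
Then $gf^e\in k\otimes_\kappa H^0(Y,N)$. Apply Lemma \ref{socle} to
the $\KK^q$-span of $H^0(Y,N)$.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{one}.}
We have
$$K_Y+qM-2N-H=eB+K_Y-H-(e\rho-q)M,$$
where $0\le e\rho-q<\rho$. Since $B$ is big, this divisor has a
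non-zero section for $q\gg0$. By Claim \ref{span}, Lemma \ref{trace}
applies. A general point $(x,y)$ of $C$ has $x\ne y$ and
$x,y\in Y_0$. So there are sections $s,s'$ of $K_Y+M$ with
$s(y)=s'(x)=0$, $s(x)\ne0$ and $s'(y)\ne0$. This contradicts
\eqref{minor}.\qed
\end{setup}

\begin{setup}{\bf Conclusion to the main theorem.}
Let $U\to S$ be a covering family of $X$ with $U\dashrightarrow X$
generically finite, and let $F$ be a general fibre, of dimension $d$.
Sections of $mK_X$ pull back to sections of $mK_U$, and these restrict
to sections of $mK_F$. If $\varphi_m$ is birational, then so is the
map given by $|mK_F|$. Thus $F$ is of general type and
$m^d\vol(F)\ge1$. This proves (i) and the inequality
$\delta_n\le r(X)$.

For the upper bound we may assume that $\pi:X\to Z$ is a morphism.
Write $K_X=\pi^*K_Z+E$ with $E$ effective and exceptional. Let
$\Delta\sim_\bQ tK_Z$ define the centre of Theorem \ref{partI}. Then
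$\pi^*\Delta+tE\sim_\bQ tK_X$ has a very general point of $X$ as an
isolated non-klt point. By Theorem \ref{one}, $\varphi_m$ is
birational whenever $m-1>2t$. Hence $r(X)\le2(1+t)$. For $n\ge2$ we
have $na\le(n+1)^3/2$ and $a/n\le n+1$, so that
$$2a^2(na)^{H_n-1}=\frac{2a}n\,(na)^{H_n}\le(n+1)^{3H_n+1}.$$
This gives the upper bound. Since $\delta_k\le\delta_n$, it implies
$$r(X)\le(n+1)\bigl((n+1)^3\delta_n\bigr)^{H_n}.$$
In the situation of (ii) we have $r(X)>m$, and therefore
$$\delta_n>(n+1)^{-3}\Bigl(\frac m{n+1}\Bigr)^{1/H_n}\ge1.$$
Statement (ii) follows from the definition of $\delta_n$, and Theorem
\ref{main} is proved.\qed
\end{setup}

\section{\bf Application and open problems}

\begin{setup}{\bf Proof of Theorem \ref{app}.}
Put $u_d=-\frac1d\log v_d$ and $U_k=\max\{0,u_1,\dots,u_k\}$. Members
of covering families are of general type, so $\log\delta_k(X)\le U_k$.
By Theorem \ref{main}, every $n$-fold $X$ of general type satisfies
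\begin{equation}\label{X}
-\tfrac1n\log\vol(X)\le\log r(X)
\le\max\{-\tfrac1n\log\vol(X),\,U_{n-1}\}+R_n,
\end{equation}
where
$$R_n=\sum_{k=1}^{n-1}\frac{U_k}{k+1}+(3H_n+1)\log(n+1).$$
In particular
\begin{equation}\label{rn}
u_n\le\log r_n\le U_n+R_n.
\end{equation}
By \eqref{etw} we have $u_n>2^{n/2}(\log2)/n$ for $n\gg0$.

(i) Let $d\le n$ and $s=\lfloor n/d\rfloor$, so that $sd>n/2$. Take the
product of $s$ copies of a $d$-fold of volume $v_d$ with $n-sd$ curves
of genus $2$. Its volume is at most $n!\,2^nv_d^s$. If $u_d\ge0$, this
gives $u_n\ge\frac12u_d-\log(2n)$. So $U_n\le2u_n+2\log(2n)$ for large
$n$, and \eqref{rn} yields
$$\log r_n\le H_nU_n+O(\log^2n)\le(2+o(1))\,u_n\log n.$$

(ii) Since $4/3<\sqrt2$, the sequence $(3/4)^nU_n$ tends to infinity.
So there are infinitely many $n$ for which its $n$-th term is positive
and at least as large as all earlier terms. For such $n$,
$$U_k\le(3/4)^{n-k}U_n\quad\text{for all }k\le n.$$
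It follows that $U_n=u_n$, that $U_{n-1}\le\frac34u_n$, and that
$R_n=O(u_n/n)$. By \eqref{rn}, $\log r_n=(1+O(1/n))u_n$.

Now let $n$ be large and of this kind, and suppose that
$r(X)\ge r_n^{4/5}$. Then
$\log r(X)\ge\frac45u_n>U_{n-1}+R_n$. So the maximum in \eqref{X} is
attained by its first entry, and
$$0\le\log r(X)+\tfrac1n\log\vol(X)\le R_n
=O\bigl(\tfrac1n\log r(X)\bigr).$$
This is the last assertion.\qed
\end{setup}

\begin{setup}{\bf Open problems.}
\begin{itemize}
\item[(1)] Is $r_n=v_n^{-(1+o(1))/n}$ along all $n$? By the proof
above, it would be enough to know that $u_{n+1}\ge(1+c)u_n$ for some
$c>0$ and all large $n$.
\item[(2)] Can the exponent $1/H_n$ in Theorem \ref{main}(ii) be
replaced by a positive constant independent of $n$?
\item[(3)] Does Theorem \ref{one} have a proof that stays in
characteristic zero?
\end{itemize}
\end{setup}

\end{document}
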